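# Cycle structure of permutations weighted by inversions or displacement

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the scaling limit of the cycle structure of a random permutation of $[n]$ weighted by $q^{\operatorname{inv}}$ as $q\to1$, uniformly in $n$. The same limit governs permutations weighted by a convex function of their displacements. In all of these models, the way in which finitely many points are distributed among cycles is asymptotically given by Kingman's coalescent with mutation, on a length scale proportional to the square of the typical displacement. For inversions this scale is $\zeta(2)/(1-q)^2$. We deduce the location of the transition from macroscopic to localized cycles, the limiting cycle type throughout the critical window, and an explicit law for the length of a localized cycle. The Poisson–Dirichlet theorem of Gladkich and Peled is recovered as a special case.

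**Keywords:** permutation statistics, inversions, cycle type, Mallows measure, band permutations, coalescent

## 1. Introduction

For a permutation $\pi$ in the symmetric group $\mathfrak S_n$, let $\operatorname{inv}(\pi)$ count the pairs $i<j$ with $\pi(i)>\pi(j)$, and let $\operatorname{maj}(\pi)$ be the sum of the positions $i$ with $\pi(i)>\pi(i+1)$. MacMahon proved that these two statistics have the same distribution. They part ways once the cycle type is recorded as well.

The major index depends only on the descent set, so the theorem of Gessel and Reutenauer [10] yields its distribution on every conjugacy class; see Fulman [8]. Gessel and Zhuang [11] found plethystic formulas that do the same for peaks, left peaks and up-down runs. The inversion number is not a function of the descent set, and we know of no such formula for it. Its effect on cycles has instead been studied asymptotically.

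For this purpose one gives $\pi$ probability proportional to $q^{\operatorname{inv}(\pi)}$, which is the *Mallows measure*. If $q=e^{-1/W}$ and $n\ge W$, then $|\pi(i)-i|$ is typically of order $W$. The same is true for the *band permutations*, which have weights

$$\exp\Big(-\sum_{i=1}^n V\Big(\frac{\pi(i)-i}{W}\Big)\Big)\tag{1.1}$$

with $V$ convex. The main examples are $V(z)=|z|^r$ for $r\ge1$.

Gladkich and Peled [12] proved that, under the Mallows measure with $W\ge 1$, the cycle containing a given point has expected length of order $\min\{W^2,n\}$. They also proved that for $n\ll W^2$ the cycle lengths obey the Poisson–Dirichlet law, as they do for a uniform permutation. Outside that regime their results give orders of magnitude. Short cycles were studied by Mukherjee [16] for $W$ of order $n$, and by He, Müller and Verstraaten [13] for fixed $q$.

Less is known about (1.1). Biskup and Richthammer [2] classified the infinite-volume measures, and Fyodorov and Muirhead [9] determined the size of the displacements for $V(z)=|z|$. By analogy with random band matrices, the cycles have been expected to localize on the scale $W^2$. The best general bound known to us is $W^3$, from the preprint [3]. Elboim and Peled [4] obtained limit laws for a different, exactly solvable model in which the positions of the points are also random.

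We determine the limit law for all of these weights and all $n$. Each model has a length scale $\gamma=\sigma^2W^2/2$, where $\sigma^2W^2$ is asymptotically the variance of a displacement away from the boundary. For the Mallows measure,

$$\gamma\sim\frac{\zeta(2)}{(1-q)^2}.$$

Our main result, Theorem 3.1, says that as $W\to\infty$ the partition of any $k$ points into cycles is described by one universal coalescent process, run on the scale $\gamma$. For two distinct points it reads

$$\mathbb P(x\text{ and }y\text{ lie in the same cycle})=\tfrac12e^{-|x-y|/\gamma}+o(1),\tag{1.2}$$

uniformly in $n$, $x$ and $y$. Let $\mathcal C_x$ denote the cycle containing $x$. If the distance from $x$ to both ends of $[n]$ is much larger than $\gamma$, we obtain

$$\mathbb E\,e^{-\lambda|\mathcal C_x|/\gamma}\longrightarrow1-\left(\frac{I_1(2\sqrt\lambda)}{I_0(2\sqrt\lambda)}\right)^{2}\qquad(\lambda\ge0),\tag{1.3}$$

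where $I_0$ and $I_1$ are modified Bessel functions. If $n/\gamma$ converges, the normalized cycle type converges to a member of a one-parameter deformation of the Poisson–Dirichlet law. To our knowledge these limits are new even for the Mallows measure.

The proof reveals the permutation one site at a time and follows the unfinished pieces of its cycles. This exposure process is due to Gladkich and Peled. Our contribution is to compute the asymptotic rate at which marked pieces join, using only local rearrangements of the permutation. The rate turns out to be the density of common ladder points of two independent random walks.

Section 2 introduces the models and the coalescent, and proves the estimates and laws of large numbers that we need. Section 3 proves the main theorem. We apply it to the cycle containing a given point in Section 4 and to the cycle type in Section 5. Section 6 lists some questions that remain open.

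## 2. Preliminaries

### 2.1. The two models

Let $W\ge1$ be real, and let $\pi\in\mathfrak S_n$ have probability proportional to $e^{-H(\pi)}$. We treat two models together, each with an associated probability density $\rho$ on $\mathbb R$.

**(I)** $H(\pi)=\operatorname{inv}(\pi)/W$, and $\rho(z)=1/(4\cosh^2(z/2))$.

**(II)** $H(\pi)=\sum_iV((\pi(i)-i)/W)$, and $\rho=e^{-V}/\int e^{-V}$. Here $V$ is a fixed even convex function with $V(0)=0$ that is bounded by a polynomial and is not identically zero.

Define
$$\sigma^2:=\int z^2\rho(z)\,dz,\qquad \gamma:=\sigma^2W^2/2.$$
Thus $\gamma=\zeta(2)W^2$ in model (I), $\gamma=W^2$ for $V(z)=|z|$, and $\gamma=W^2/2$ for $V(z)=z^2/2$.

Positive constants $C$ and $c$ may change from line to line, but never depend on $n$ or $W$. A quantity is *negligible*, written $O(W^{-\infty})$, if it is $O(W^{-A})$ for every $A$, uniformly in the other parameters. We set $\Lambda:=(\log W)^2$ and assume that $W$ is large.

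Elements of $[n]$ are called *sites*. The pair $(i,\pi(i))$ is the *entry* in row $i$ and column $\pi(i)$, and its *length* is $|\pi(i)-i|$. Both models have the following properties, for some exponent $d\ge1$.

**(S)** The law of $\pi$ is invariant under inversion and under conjugation by $i\mapsto n+1-i$.

**(M)** If $i<i'$ and $\pi(i)>\pi(i')$, then exchanging these two values does not increase $H$.

**(L)** Suppose that $\alpha,\beta\in\mathfrak S_n$ each move at most $m$ sites, and move them by at most $\ell\le W$. Passing from $\pi$ to $\alpha\pi\beta^{-1}$ moves the entry $(i,j)$ to $(\beta(i),\alpha(j))$. If every entry that is lengthened had length at most $KW$, where $K\ge1$, then
$$H(\alpha\pi\beta^{-1})-H(\pi)\le CmK^d\ell/W.$$

In model (II), property (M) follows from convexity. Property (L) holds because $V$ is nondecreasing in $|z|$ and has slope of polynomial growth. In model (I), property (L) holds because $\operatorname{inv}$ is subadditive and $\alpha$ and $\beta$ have $O(m\ell)$ inversions.

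We often use (L) through the following observation.

**Lemma 2.1.** *Let $\Psi$ be a bijection of a finite probability space. Suppose that $\mathbb P(\Psi\omega)\ge e^{-\epsilon}\mathbb P(\omega)$ for all $\omega$ outside a set of probability $\delta$. Then the laws of $\omega$ and $\Psi\omega$ are within total variation distance $\epsilon+\delta$.*

*Proof.* The distance is $\sum_\omega(\mathbb P(\omega)-\mathbb P(\Psi\omega))^+$. ∎

### 2.2. The coalescent, and two quoted results

A *state* is a partition of a subset of $[k]$ in which each block is marked *open* or *closed*. Given real numbers $z_1,\dots,z_k$, run the following Markov chain along $\mathbb R$ from left to right, starting from the empty state.

- At position $z_i$, the open block $\{i\}$ is added.
- Each ordered pair $(A,B)$ of open blocks is *joined* at rate $1$. If $A\ne B$, they are replaced by the open block $A\cup B$. If $A=B$, this block becomes closed.

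Eventually all blocks are closed, and we denote the resulting random partition of $[k]$ by $\mathcal K(z_1,\dots,z_k)$. This is Kingman's coalescent [15] with mutation parameter $1$ and samples taken at different times. In population genetics it describes the infinitely-many-alleles model of Ethier and Kurtz [5]. The next fact is a form of the Ewens sampling formula.

**Lemma 2.2.** *If the chain has $r$ open blocks and no more are to be added, then these blocks are eventually grouped like the cycles of a uniform element of $\mathfrak S_r$.*

*Proof.* Regard each of the $r$ blocks as a vertex, and each later open block as a directed path. Joining $(A,B)$ adds an edge from the last vertex of $A$ to the first vertex of $B$. Each new edge is uniform among those that extend the current partial bijection, so the final bijection is uniform. ∎

We quote two standard results.

**Large deviations** ([19]; see also [17, 14]). For uniform $\pi\in\mathfrak S_L$, the measure $\frac1L\sum_i\delta_{(i/L,\pi(i)/L)}$ satisfies a large deviation principle in the weak topology with speed $L$. The rate is $\iint g\log g$ for a measure on $[0,1]^2$ with density $g$ and uniform marginals, and is infinite otherwise.

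**Ladder heights** ([7, Chapters XI, XII, XVIII]). Consider a random walk with the symmetric step density $\rho$. Its first ascending ladder height $Z$ has mean $\sigma/\sqrt2$, by a theorem of Spitzer. Let $\chi_\epsilon(z)$ be the probability that the walk started at $z<0$ makes its first visit to $[0,\infty)$ in $[0,\epsilon)$. By the renewal theorem,

$$\chi_\epsilon:=\lim_{z\to-\infty}\chi_\epsilon(z)=\frac1{\mathbb EZ}\int_0^\epsilon\mathbb P(Z>u)\,du,\qquad\text{so}\qquad\lim_{\epsilon\to0}\frac{\chi_\epsilon}{\epsilon}=\frac{\sqrt2}{\sigma}.\tag{2.1}$$

### 2.3. Crossings and long entries

Let $\kappa_t:=\#\{i\le t:\pi(i)>t\}$, which also equals $\#\{j\le t:\pi^{-1}(j)>t\}$.

**Lemma 2.3.** *There is a constant $K_0$ such that $\mathbb E[\kappa_t;\ \kappa_t>K_0W]\le Ce^{-cW}$ for all $t$.*

*Proof.* It suffices to prove that $r^2\,\mathbb P(\kappa_t=r)\le CW^2\,\mathbb P(\kappa_t=r-1)$.

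In model (I), put $q=e^{-1/W}$ and $N_{s,u}:=\#\{i\le s:\pi(i)>u\}$. The binary word that records which values exceed $u$ has law proportional to $q^{\operatorname{inv}}$. Splitting this word after position $s$ shows that $\mathbb P(N_{s,u}=r)$ is proportional to $q^{r(r+u-s)}\binom sr_q\binom{n-s}{r+u-s}_q$. Hence

$$\frac{\mathbb P(N_{s,u}=r)}{\mathbb P(N_{s,u}=r-1)}=q^{2r-1+u-s}\,\frac{(1-q^{s-r+1})(1-q^{n-u-r+1})}{(1-q^r)(1-q^{r+u-s})}.\tag{2.2}$$

For $s=u=t$ this is at most $eW^2/r^2$.

In model (II), an *uncrossing* at $t$ chooses entries $(i,j)$ and $(i',j')$ with $i\le t<j$ and $j'\le t<i'$, and replaces them by $(i,j')$ and $(i',j)$. It lowers $\kappa_t$ by one and raises no $\kappa_s$. The resulting drop in $H$ is an additive function of the rectangle $[i,i']\times[j',j]$, and is nonnegative by convexity. The rectangle contains $[a,b]^2$, where $a=\max(i,j')$ and $b=\min(i',j)$. The drop is therefore at least $2V((b-a)/W)$.

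A permutation with $\kappa_t=r$ has $r^2$ uncrossings. Given the result and the pair $(a,b)$, there are at most four possibilities for the two new entries. Moreover, $\sum_{a\le t<b}e^{-2V((b-a)/W)}\le CW^2$. So if $\mathcal E$ is any set of permutations with $\kappa_t=r$, and $\mathcal E'$ is the set of their uncrossings, then

$$r^2\,\mathbb P(\mathcal E)\le CW^2\,\mathbb P(\mathcal E').\tag{2.3}$$

This proves the lemma. ∎

Let $\mathcal F_t$ be the $\sigma$-field generated by the entries of $\pi$ that lie in $[t]\times[t]$.

**Lemma 2.4.**

(a) *Let $G\in\mathcal F_t$, and let $h\le t+W$ be an $\mathcal F_t$-measurable site. For $K\ge0$,*
$$\mathbb P(G,\ \pi(h)>t+KW)\le Ce^{-cK}\,\mathbb P(G)+O(W^{-\infty}).$$
*The same holds with $\pi^{-1}$ in place of $\pi$.*

(b) *The entry in a given row or column has length greater than $KW$ with probability at most $Ce^{-cK}+O(W^{-\infty})$.*

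(c) *For a given $t$, the probability that some entry $(i,j)$ with $\min(i,j)\le t\le\max(i,j)$ has length greater than $\Lambda W$ is negligible.*

*Proof.* Let $u\ge t+W$ be an integer and let $v=u+\lceil4K_0W\rceil$. Suppose that $\pi\in G$ and $\pi(h)>v$. At least $v-u-\kappa_u-\kappa_v$ sites $r\in(u,v]$ have $\pi(r)\in(u,v]$.

For such an $r$, exchange $\pi(h)$ and $\pi(r)$. This leaves the entries in $[t]\times[t]$ unchanged, and does not increase $H$ by (M). In the new permutation the image of $h$ exceeds $u$, and $r$ is one of the sites counted by $\kappa_v$. Therefore
$$\mathbb E[v-u-\kappa_u-\kappa_v;\ G,\ \pi(h)>v]\le\mathbb E[\kappa_v;\ G,\ \pi(h)>u].$$
By Lemma 2.3,
$$\mathbb P(G,\pi(h)>v)\le\tfrac12\mathbb P(G,\pi(h)>u)+Ce^{-cW}.$$
Iteration and (S) give (a), and (b) follows from (a) and (S).

For (c), we may assume that $\kappa_t\le K_0W$. The set of $i\le t$ with $\pi(i)>t$ is $\mathcal F_t$-measurable, so we can apply (a) with $K=\Lambda/3$ to each of its elements in turn. Now repeat this for the images of $\pi$ under the symmetries (S), and with $t-1$ in place of $t$. ∎

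### 2.4. Local laws of large numbers

For $f\in C_c(\mathbb R^{m+1})$, define
$$S_t(f):=\frac1W\sum_{y\in[n]}f\Big(\frac{y-t}W,\frac{\pi(y)-t}W,\dots,\frac{\pi^m(y)-t}W\Big)$$
and
$$\langle f\rangle:=\int f(z_0,\dots,z_m)\prod_{r=1}^m\rho(z_r-z_{r-1})\,dz_0\cdots dz_m.$$
For fixed $f$, the variables $S_t(f)$ are uniformly bounded.

**Lemma 2.5.** *Let $W\to\infty$, and let $J\subseteq[n]$ be intervals with $|J|/W\to\infty$. Then for every $f\in C_c(\mathbb R^2)$,*
$$\frac1{|J|}\sum_{t\in J}\mathbb E\,|S_t(f)-\langle f\rangle|\longrightarrow0.$$

*Proof.* We begin with model (I), for which the analogous result with $n$ of order $W$ is due to Starr [18]. Suppose that $t/W$ and $(n-t)/W$ tend to infinity. Put $s=t+\lfloor aW\rfloor$ and $u=t+\lfloor bW\rfloor$.

The ratio (2.2) decreases with $r$. When $r/W\to w>\max(0,a-b)$, it tends to $1/((e^w-1)(e^{w+b-a}-1))$. This limit equals $1$ at $w=\log(1+e^{a-b})$, so $N_{s,u}/W\to\log(1+e^{a-b})$ in probability. That number is the integral of $\rho(z_1-z_0)$ over $\{z_0\le a,\ z_1>b\}$. The claim follows by inclusion–exclusion and approximation of $f$ by step functions.

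Now consider model (II), and let constants depend on $f$. Fix $\delta>0$ and a large integer $N$, and put $L=\lfloor NW\rfloor$. It suffices to show that the event
$$\sum_{t=u+1}^{u+L}|S_t(f)-\langle f\rangle|>\delta L\tag{2.4}$$
has probability tending to $0$, uniformly in $0\le u\le n-L$.

We may assume that $\kappa_u,\kappa_{u+L}\le K_0W$. Uncross at $u$ and then at $u+L$ until both numbers vanish. This changes $O(W)$ entries, and so changes the sum in (2.4) by $O(W)$. By (2.3), the set of resulting permutations has probability at least $e^{-CW}$ times that of the original event, because $\sum_r(CW^2)^r/r!^2\le e^{2\sqrt C\,W}$.

Given that $\kappa_u=\kappa_{u+L}=0$, the restriction of $\pi$ to $(u,u+L]$ follows model (II) on $\mathfrak S_L$. Entries outside this interval contribute $O(W)$ to the sum. It therefore suffices to prove the following claim: when $n=L$ and $u=0$, the sum exceeds $\delta L/2$ with probability at most $e^{-c_\delta NW}$ for large $W$, where $c_\delta>0$ does not depend on the large integer $N$.

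By the large deviation principle and Varadhan's lemma, the measure $\frac1W\sum_i\delta_{(i/W,\pi(i)/W)}$ satisfies a large deviation principle with speed $W$ and rate $\mathcal I-\min\mathcal I$. Here
$$\mathcal I(g)=\iint_{[0,N]^2}g(x,y)\log\frac{g(x,y)}{\rho(y-x)}\,dx\,dy$$
for densities $g$ whose two marginals equal $1$.

First we show that $\min\mathcal I\le C$. The function $w(x)=1-\int_0^N\rho(y-x)\,dy$ is positive and uniformly Lipschitz on $[0,N]$, and its integral is at most $C$. Let $g_1(x,y)=w(x)w(y)/\int_j^{j+1}w$ on each square $[j,j+1]^2$, and let $g_1=0$ elsewhere. The Lipschitz bound gives $g_1\le C$. The density $g=\rho(y-x)+g_1$ has the required marginals, and
$$\mathcal I(g)\le\iint \frac{g\,g_1}{\rho(y-x)}\le C\iint g_1\le C.$$

Next, Pinsker's inequality for each $x$, followed by Cauchy–Schwarz, gives $\mathcal I(g)\ge D^2/(2N)$. Here $D$ is the $L^1$ distance between $g$ and $\rho(y-x)$ on $[0,N]\times\mathbb R$. Up to $o(1)$, the sum in (2.4) divided by $W$ is the weakly continuous functional
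$$\int_0^N\Big|\iint f(x-z,y-z)\,dg-\langle f\rangle\Big|\,dz,$$
which is at most $C(D+1)$. If this functional is at least $\delta N/4$, then $\mathcal I\ge c\delta^2N$ for large $N$. The claim follows. ∎

Call a sequence of parameters $(W,n,t)$ with $W\to\infty$ *regular* if $S_t(f)\to\langle f\rangle$ in probability for all $f\in C_c(\mathbb R^2)$. Regularity forces $t/W\to\infty$ and $(n-t)/W\to\infty$. We show next that it controls any fixed number of steps. The method is that of exchangeable pairs.

**Lemma 2.6.** *Along a regular sequence, $S_t(f)\to\langle f\rangle$ in probability for all $m\ge1$ and all $f\in C_c(\mathbb R^{m+1})$.*

Each coordinate separately is equidistributed over the sites, so no mass escapes to infinity. The convergence therefore extends to bounded, almost everywhere continuous $f$ whose support is bounded in one coordinate. In particular, among the sites within $O(W)$ of $t$, the expected number on cycles of length at most $m$ is $o(W)$. By (S), the lemma also applies to $\pi^{-1}$.

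*Proof.* Assume the result for $m$. It suffices to treat $f=f_1(z_0,\dots,z_m)f_2(z_{m+1})$, with $f_1$ and $f_2$ continuous, compactly supported and bounded by $1$. Write $S_t(f)=\frac1W\sum_yu(y)v(y)$, where $u(y)$ is $f_1$ evaluated at the rescaled path $\pi^{-m}(y),\dots,y$, and $v(y)$ is $f_2$ evaluated at the rescaled site $\pi(y)$.

Divide the relevant range of $y$ into intervals of $\lfloor\eta W\rfloor$ sites, called *cells*. For a cell $B$, with bars denoting averages over $B$, put
$$D:=\overline{uv}-\bar u\,\bar v=\frac1{2|B|^2}\sum_{y,y'\in B}(u(y)-u(y'))(v(y)-v(y')).$$
Then $\mathbb ED^2$ is half the average over $y,y'$ of $\mathbb EZ_{y,y'}$, where
$$Z_{y,y'}:=(u(y)-u(y'))(v(y)-v(y'))D.$$

Replace $\pi$ by $(y\,y')\pi$. By (L), Lemma 2.4(b) with $K=\eta^{-1/(2d)}$, and Lemma 2.1, this changes the law of $\pi$ by $O(\sqrt\eta)+o(1)$.

Suppose that neither $y$ nor $y'$ occurs among $\pi^{-r}(y)$ and $\pi^{-r}(y')$ for $1\le r\le m$. By the induction hypothesis, this fails with probability $o(1)$ on average over $y,y'$. In this case the replacement has three effects:

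- it fixes $v(y)$ and $v(y')$;
- it exchanges $u(y)$ and $u(y')$, up to an error $\omega(\eta)$, where $\omega$ is the modulus of continuity of $f_1$;
- it changes $D$ by $O(m/|B|)$.

Thus it reverses the sign of $Z_{y,y'}$, up to $O(\omega(\eta))+o(1)$. It follows that $\mathbb ED^2=O(\sqrt\eta+\omega(\eta))+o(1)$.

Consequently $S_t(f)$ is close in $L^1$ to $\sum_B(|B|/W)\,\bar u\,\bar v$ when $\eta$ is small. The averages $\bar u$ and $\bar v$ converge in probability, by the induction hypothesis and by regularity. The limit of this sum tends to $\langle f\rangle$ as $\eta\to0$. ∎

## 3. The general limit theorem

For distinct sites $x_1,\dots,x_k$, let $\Pi(x_1,\dots,x_k)$ be the partition of $[k]$ in which $i$ and $j$ share a block when $x_i$ and $x_j$ lie in the same cycle of $\pi$.

**Theorem 3.1.** *Fix $k$, and let $W\to\infty$ in model (I) or (II).*

(a) *The total variation distance between*
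$$\Pi(x_1,\dots,x_k)\qquad\text{and}\qquad\mathcal K(x_1/\gamma,\dots,x_k/\gamma)$$
*tends to $0$, uniformly in $n$ and in the distinct sites $x_1,\dots,x_k$.*

(b) *Uniformly in $n$ and in $x\le t\le n-W$,*
$$\mathbb P(\max\mathcal C_x>t)=e^{-(t-x)/\gamma}+o(1).$$

Take $k=2$ and $x<y$. The first block is still open when the second arrives with probability $e^{-(y-x)/\gamma}$, and then the two are grouped together with probability $1/2$. This gives (1.2).

The proof needs some preparation. In this section, constants may depend on $k$.

### 3.1. Arcs and links

Draw an edge $i\to\pi(i)$ for each entry in $[t]\times[t]$. The resulting graph on $[t]$ consists of cycles and $\kappa_t$ directed paths, which are called the *arcs* at time $t$. The last site $h$ of an arc is its *head*, and satisfies $\pi(h)>t$. The first site $\tau$ is its *tail*, and satisfies $\pi^{-1}(\tau)>t$. All of these objects are $\mathcal F_t$-measurable. The site $t$ *links* a head $h$ to a tail $\tau$, both taken at time $t-1$, if $\pi(h)=t$ and $\pi(t)=\tau$.

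In the next two lemmas, $G\in\mathcal F_{t-1}$, and $h$ and $\tau$ are an $\mathcal F_{t-1}$-measurable head and tail at time $t-1$, defined on $G$. For an integer $1\le\ell\le\min(W,n-t+1)$, put $I=[t,t+\ell)$ and
$$E:=G\cap\{\pi(h)=t=\pi^{-1}(\tau)\},\qquad E^*:=G\cap\{\pi(h)\in I,\ \pi^{-1}(\tau)\in I\}.$$

**Lemma 3.2.** *Let $K\ge1$, and suppose that $h,\tau\ge t-KW$ on $G$. Then*
$$(1-Ce^{-cK})\,\ell^2\,\mathbb P(E)\le e^{CK^d\ell/W}\,\mathbb P(E^*)+O(W^{-\infty}),\tag{3.1}$$
$$\mathbb P(E^*)\le e^{CK^d\ell/W}\,\ell^2\,\mathbb P(E)+Ce^{-cK}+O(W^{-\infty}).\tag{3.2}$$

*Proof.* The map $(\pi,i,j)\mapsto\pi'=(t\,j)\,\pi\,(t\,i)$ is a bijection from $E\times I\times I$ to $E^*$. Indeed, it preserves the entries in $[t-1]\times[t-1]$, and we recover $j=\pi'(h)$ and $i=\pi'^{-1}(\tau)$.

The entries that move are $(h,t)$, $(t,\tau)$, and those in column $j$ and row $i$. The entry in column $j$ is not lengthened if its row is less than $t$. It has length at most $KW$ if its row lies in $[t,t+KW]$. The same applies to the entry in row $i$.

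So (L) gives $\mathbb P(\pi)\le e^{CK^d\ell/W}\mathbb P(\pi')$ unless $\pi^{-1}(j)$ or $\pi(i)$ exceeds $t+KW$. Since $E\in\mathcal F_t$, Lemma 2.4(a) bounds the probability of this exception within $E$ by $Ce^{-cK}\mathbb P(E)+O(W^{-\infty})$. Summing over $i$ and $j$ proves (3.1).

Under the inverse map, the entries $(h,j)$ and $(i,\tau)$ are not lengthened. The other entries that move lie in row $t$ or column $t$ of $\pi'$. Thus (3.2) follows from (L) and Lemma 2.4(b). ∎

For $i\le t$, define the truncated *age*
$$a_t(i):=1+\min\{(t-i)/W,\ \Lambda\}.$$

**Lemma 3.3.**

(a) *We have*
$$\mathbb P(E)\le C\,\mathbb E\left[\frac{a_t(h)^{2d}a_t(\tau)^{2d}}{W^2}+\frac1{(n-t+1)^2};\ G\right]+O(W^{-\infty}).$$

(b) *Let $y$ be a site determined by $\pi(1),\dots,\pi(t-1)$. Then $\mathbb P(\pi(t)=y)\to0$ as $W\to\infty$ and $n-t\to\infty$. The same holds with $\pi^{-1}$ in place of $\pi$.*

*Proof.* By Lemma 2.4(c), we may assume that $h,\tau\ge t-\Lambda W$. Split $G$ according to the value of $K=K_1\lceil\max(a_t(h),a_t(\tau))\rceil$, where $K_1$ is a large constant. On each part, apply (3.1) with $\ell=\min(\lceil W/K^d\rceil,n-t+1)$, and bound $\mathbb P(E^*)$ by the probability of that part. This proves (a).

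For (b), take $\ell=\min(\lfloor\sqrt W\rfloor,n-t+1)$. The map $(\pi,i)\mapsto\pi\,(t\,i)$ is injective on $\{\pi(t)=y\}\times I$, since $y$ is unchanged and $i$ becomes its preimage. Outside a negligible event, the map increases $H$ by at most $C\Lambda^d\ell/W=o(1)$. Hence $\ell\,\mathbb P(\pi(t)=y)\le1+o(1)$. ∎

### 3.2. The ends of a marked arc

Lemma 2.4 shows that most heads are young. We need the same for the head of the particular arc that contains a given site.

**Lemma 3.4.** *Let $h_t$ be the head of the arc containing $x$ at time $t$, when there is such an arc. If $x+W^{3/2}\le t\le n-W$, then*
$$\mathbb P(h_t\text{ exists and }h_t<t-KW)\le Ce^{-cK}+O(W^{-\infty}).$$
*The same holds for the tail.*

*Proof.* By Lemma 2.4(c), we may assume that $2\le K\le\Lambda$. Put
$$M_r:=1+\mathbb E[a_r(h_r)^{4d};\ h_r\text{ exists}].$$
Suppose for now only that $x+\Lambda W\le t\le n-W$, and let $s=t-\lfloor KW/2\rfloor$.

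If $h_t=h_s$, then $\pi(h_s)>t$. By Lemma 2.4(a), this has probability at most $Ce^{-cK}+O(W^{-\infty})$.

If $h_t\ne h_s$ and $h_t<t-KW$, consider the last time $r\in(s,t]$ at which the head changed. The site $r$ links $h_{r-1}$ to the tail of an arc whose head is less than $r-KW/2$. Call such an arc *old*.

Outside a negligible $\mathcal F_{r-1}$-measurable event, there are at most $K_0W$ arcs at time $r-1$, and all of their ends lie in $[r-\Lambda W,r)$. Let $N$ count the heads in $[r-\Lambda W,r-KW/2)$, and let $S$ be the sum of $a_r(\tau)^{4d}$ over the tails in $[r-\Lambda W,r)$. Minkowski's inequality and Lemma 2.4(b) give
$$\|N\|_2\le CWe^{-cK}+O(W^{-\infty}),\qquad\|S\|_2\le CW.$$

Apply Lemma 3.3(a) to each old arc. By Cauchy–Schwarz and then Hölder's inequality, the probability of such a link at $r$ is, up to negligible terms, at most
$$\frac C{W^2}\,\mathbb E\big[a_r(h_{r-1})^{2d}N^{1/2}S^{1/2};\ h_{r-1}\text{ exists}\big]\le\frac CW\,e^{-cK}M_{r-1}^{1/2}.$$
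Summing over $r$, we obtain

$$\mathbb P(h_t<t-KW)\le Ce^{-cK}\max_{t-\Lambda W\le r<t}M_r^{1/2}+O(W^{-\infty}).\tag{3.3}$$

Integration in $K$ gives $M_t\le C\max_rM_r^{1/2}$, with $r$ in the same range. We always have $M_r\le C\Lambda^{4d}$. Iterating $\lfloor\log W\rfloor$ times shows that $M_t\le C$ once $t\ge x+\Lambda W\log W$. Substituting this into (3.3) proves the result for heads, and (S) gives it for tails. ∎

Now mark the sites $x_1,\dots,x_k$. Let $\xi_t$ be the state that partitions $\{i:x_i\le t\}$ according to the arcs and cycles at time $t$. Blocks on arcs are open, and blocks on cycles are closed. We identify an open block with its arc.

If $t$ is not marked, then $\xi_t\ne\xi_{t-1}$ exactly when $t$ links the head of an open block $A$ to the tail of an open block $B$. The effect of this link is to join $(A,B)$ in the sense of Section 2.2. Lemma 3.3(a) gives, for unmarked $t$,

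$$\mathbb P(\xi_t\ne\xi_{t-1})\le\frac{C\Lambda^{4d}}{W^2}+\frac C{(n-t+1)^2}.\tag{3.4}$$

Call $t$ *interior* if $t\le n-W$ and no marked site lies in $(t-2W^{3/2},t]$. For interior $t$, Lemma 3.4 improves (3.4) to

$$\mathbb P(\xi_t\ne\xi_{t-1})\le C/W^2.\tag{3.5}$$

### 3.3. The rate of linking

**Lemma 3.5.** *Let $\xi$ be a state, and let $(A,B)$ be an ordered pair of its open blocks. Along every regular sequence in which $t$ is interior,*
$$\gamma\,\mathbb P(\xi_{t-1}=\xi,\ t\text{ links }A\text{ to }B)-\mathbb P(\xi_{t-1}=\xi)\longrightarrow0.$$

*Proof.* Let $G=\{\xi_{t-1}=\xi\}$, and let $h$ be the head of $A$ and $\tau$ the tail of $B$ at time $t-1$. Fix a small $\epsilon>0$, and define $I$, $E$ and $E^*$ with $\ell=\lfloor\epsilon W\rfloor$.

Put $K=\epsilon^{-1/(2d)}$, and restrict $G$ to the event $h,\tau\ge t-KW$. By Lemmas 3.3(a) and 3.4, this changes both $W^2\mathbb P(E)$ and $\mathbb P(E^*)$ by at most $Ce^{-cK}+o(1)$. Since $W^2\mathbb P(E)\le C$ by (3.5), Lemma 3.2 yields

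$$W^2\,\mathbb P(E)=\epsilon^{-2}\,\mathbb P(E^*)+O(\sqrt\epsilon)+o(1).\tag{3.6}$$

We will prove that

$$\mathbb P(E^*)=\chi_\epsilon^2\,\mathbb P(G)+o(1).\tag{3.7}$$

The lemma then follows from (3.6) and (2.1) on letting $\epsilon\to0$.

*Step 1: moving back in time.* Fix a large $R$, and put $s=t-\lfloor RW\rfloor$. By (3.4), the event $G':=\{\xi_s=\xi\}$ differs from $G$ with probability $o(1)$. On $G'$, let $h_s$ be the head of $A$ and $\tau_s$ the tail of $B$ at time $s$. Put $Y=\pi(h_s)$ and $Y'=\pi^{-1}(\tau_s)$.

Let $\phi_\pi(y)$ be the indicator that the sequence $y,\pi(y),\pi^2(y),\dots$ reaches $[t,n]$ and first does so in $I$. Define $\psi_\pi(y)$ in the same way using $\pi^{-1}$. On $G\cap G'$, the indicator of $E^*$ is $\phi_\pi(Y)\psi_\pi(Y')$.

Fix a small $\eta$, and consider the first $\lfloor R/(2\eta)\rfloor$ cells of $\lfloor\eta W\rfloor$ sites to the right of $s$. Let $G''$ be the part of $G'$ on which both $Y$ and $Y'$ lie in these cells. By Lemma 2.4(a), $\mathbb P(G'\setminus G'')\le Ce^{-cR}+o(1)$.

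*Step 2: randomizing $Y$ and $Y'$.* On $G''$, choose $y$ and $y'$ independently and uniformly from the cells containing $Y$ and $Y'$. Put $\pi'=(Y\,y)\,\pi\,(Y'\,y')$. Then $\pi'$ has the same entries as $\pi$ in $[s]\times[s]$, and it satisfies $\pi'(h_s)=y$ and $\pi'(y')=\tau_s$. Hence $(\pi,y,y')\mapsto(\pi',Y,Y')$ is an involution on $G''$. Extend it by the identity outside $G''$.

The entries that move are $(h_s,Y)$, $(Y',\tau_s)$, and those in column $y$ and row $y'$. Put $K'=\eta^{-1/(2d)}$, and take $\eta$ so small that $K'\ge R$. By Lemmas 3.4 and 2.4(b), all four entries have length at most $K'W$, except with probability $CR\eta^{-1}e^{-cK'}+o(1)$. By (L) and Lemma 2.1,
$$\mathbb E[\phi_\pi(Y)\psi_\pi(Y');\,G'']=\mathbb E[\phi_{\pi'}(y)\psi_{\pi'}(y');\,G'']+O(R\sqrt\eta)+o(1).$$

*Step 3: passing to random walks.* For fixed $m$, the first $m$ steps of the orbit of $y$ are the same under $\pi$ and $\pi'$, unless the orbit under $\pi$ meets $h_s$, $Y'$, $y'$ or $\pi^{-1}(y)$. The first three possibilities have probability $O(m/(\eta W))$. The last requires $y$ to lie on a short cycle, which has probability $o(1)$ by Lemma 2.6.

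Lemma 2.6 applies to each of the finitely many cells. It shows that the orbit of $y$ reaches $[t,n]$ within $m$ steps, except with a probability that is asymptotically small when $m$ is large, because the limiting walk is recurrent. The same statements hold for the backward orbit of $y'$. We may therefore replace $\phi_{\pi'}(y)\psi_{\pi'}(y')$ by $\phi_\pi(y)\psi_\pi(y')$, with an error $o(1)$ in expectation.

Given $\pi$, the expectation of this product is the average of $\phi_\pi$ over one cell times the average of $\psi_\pi$ over another. By Lemma 2.6, each such average converges in probability to an average of $\chi_\epsilon(z)$ over an interval contained in $[-R,-R/2]$. Thus
$$\limsup\big|\mathbb P(E^*)-\chi_\epsilon^2\,\mathbb P(G)\big|\le C\Big(e^{-cR}+R\sqrt\eta+\sup_{z\le-R/2}|\chi_\epsilon(z)-\chi_\epsilon|\Big).$$
Letting $\eta\to0$ and then $R\to\infty$ proves (3.7). ∎

### 3.4. Proof of the theorem

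*Proof of Theorem 3.1.* It suffices to consider an arbitrary sequence of parameters with $W\to\infty$. Put $M=\min(n,\lfloor W^{1/4}\rfloor)$ and $T=n-M$. Let $\mu_t$ be the law of $\xi_t$. Let $\tilde\mu_t$ be the law at position $t/\gamma$ of the chain of Section 2.2, with $z_i=x_i/\gamma$. We first show that

$$\max_{t\le T}\|\mu_t-\tilde\mu_t\|_1\longrightarrow0.\tag{3.8}$$

There is nothing to prove if $T=0$, so assume that $T>0$, in which case $M\to\infty$.

Let $Q$ be the generator of the joining moves. We have $\tilde\mu_t=\tilde\mu_{t-1}P_t$, where $P_t$ is $e^{Q/\gamma}$, followed by the addition of an open singleton if $t$ is marked. Put $e_t:=\|\mu_t-\mu_{t-1}P_t\|_1$. Since $P_t$ is a contraction, step $t$ increases $\|\mu_t-\tilde\mu_t\|_1$ by at most $e_t$. Also $e_t=0$ before the first marked site. Fix $R>0$, and divide the remaining $t\le T$ into four classes.

*Marked sites.* Such a site merely adds an open singleton to the state, unless one of the following occurs:

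- $\pi(t)=t$;
- $\pi(t)$ is the tail of a marked arc;
- $\pi^{-1}(t)$ is the head of a marked arc;
- $\pi(t)$ is the tail of the arc whose head is $\pi^{-1}(t)$.

Each of these has probability $o(1)$ by Lemma 3.3(b). Hence $e_t\to0$.

*Other sites that are not interior.* By (3.4), the sum of $e_t$ over these sites is $O(\Lambda^{4d}W^{-1/2}+1/M)=o(1)$.

*Interior sites at most $R\gamma$ beyond a marked site.* Here $\gamma e_t\le C$ by (3.5), and $\gamma e_t\to0$ along regular sequences by Lemma 3.5. Choose a countable dense family $f_1,f_2,\dots$ in $C_c(\mathbb R^2)$, and put
$$D(t):=\sum_r2^{-r}\min\big(1,\ \mathbb E|S_t(f_r)-\langle f_r\rangle|\big).$$
A sequence is regular exactly when $D(t)\to0$. So $\gamma e_t$ is uniformly small when $D(t)$ is small and $W$ is large. The sites in this class lie in at most $k$ intervals in $[n]$, of lengths between $W^{3/2}$ and $R\gamma$. By Lemma 2.5, the average of $D(t)$ over each interval tends to $0$. Hence the sum of $e_t$ over this class is $o(1)$.

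*All other sites.* These form at most $k$ intervals containing no marked site. At the start of each one, the limiting chain has an open block with probability at most $ke^{-R}+o(1)$, since the block containing a given element closes at rate $1$. Neither process moves when all its blocks are closed. Each interval therefore increases the distance between the two laws by at most a constant times the sum of $e^{-R}+o(1)$ and the distance at its start.

Altogether, the limit superior in (3.8) is at most $Ce^{-R}$. Letting $R\to\infty$ proves (3.8). The case $k=1$ is part (b).

It remains to treat the last $M$ sites, which form the set $J=(T,n]$. Let $\alpha$ and $\beta$ be independent uniform permutations of $J$. Outside a negligible event, replacing $\pi$ by $\alpha\pi\beta$ increases $H$ by at most $CM^2\Lambda^d/W=o(1)$. By Lemma 2.1, we may work with $\alpha\pi\beta$ in place of $\pi$. This does not affect $\xi_T$.

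Let $\hat\pi$ be the permutation of $J$ obtained by deleting all other sites from the cycles of $\pi$. The corresponding permutation for $\alpha\pi\beta$ is $\alpha\hat\pi\beta$, which is uniform and independent of $(\pi,\beta)$. An arc at time $T$ with tail $\tau$ lies on the cycle of the site $\beta^{-1}\pi^{-1}(\tau)\in J$. For the marked arcs these sites are distinct. If $T>0$, they avoid the marked sites in $J$ with probability $1-O(k^2/M)$, and if $T=0$ there are no arcs.

The cycles of a uniform permutation partition any $r$ given points as the cycles of a uniform element of $\mathfrak S_r$ do. So the open blocks of $\xi_T$, together with the marked sites in $J$, are asymptotically grouped in this way.

In the limiting chain, the remaining singletons arrive within distance $M/\gamma=o(1)$. By Lemma 2.2, it groups the same objects in the same way, with probability $1-o(1)$ under a suitable coupling. Together with (3.8), this proves (a). ∎

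## 4. The cycle containing a given point

Consider the Wright–Fisher diffusion on $[0,1]$ with generator
$$\mathcal Af(u)=u(1-u)f''(u)-uf'(u);$$
see [6, Chapter 10]. Let $X_0$ be uniform on $[0,1]$. Given $X_0$, let $(X_z)_{z\ge0}$ and $(X_{-z})_{z\ge0}$ be independent copies of this diffusion started at $X_0$. The next theorem says that $X_z$ is the fraction of the sites near $x+z\gamma$ that belong to $\mathcal C_x$.

**Theorem 4.1.** *Let $W\to\infty$, and suppose that $x/\gamma\to z_-$ and $(n-x)/\gamma\to z_+$, where $z_\pm\in[0,\infty]$. Then the random measure*
$$\mathsf m_x:=\frac1\gamma\sum_{y\in\mathcal C_x}\delta_{(y-x)/\gamma}$$
*converges in distribution, in the weak topology, to the measure $X_z\,dz$ on $(-z_-,z_+)$. In particular,*
$$\frac{|\mathcal C_x|}{\gamma}\ \Longrightarrow\ \int_{-z_-}^{z_+}X_z\,dz.$$

The proof uses the classical duality between this diffusion and the coalescent.

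**Lemma 4.2.** *The partition $\mathcal K(0,z_1,\dots,z_k)$ has a single block with probability $\mathbb E[X_{z_1}\cdots X_{z_k}]$.*

*Proof.* We have
$$\mathcal Au^r=r(r-1)(u^{r-1}-u^r)-ru^r.$$
The coefficients are the rates at which $r$ open blocks undergo a merger or a closure.

Arrange the points $0,z_1,\dots,z_k$ as $y_0\le\dots\le y_k$, and let $N$ be the number of open blocks just after the last one is added. The formula above and the Markov property give
$$\mathbb E_u\prod_{i=0}^kX_{y_k-y_i}=\mathbb E[u^N;\ \text{no block closes before }y_k],$$
where the diffusion starts at $u$. By Lemma 2.2, the $N$ blocks end in a single block with probability $1/N=\int_0^1u^{N-1}du$. The probability we want is therefore
$$\int_0^1\mathbb E_u\prod_{i=0}^kX_{y_k-y_i}\ \frac{du}u.$$

Since $\mathcal Af=u((1-u)f')'$, the semigroup is symmetric with respect to $du/u$ on polynomials that vanish at $0$. We may thus move the starting point from $y_k$ to the point $0$, running the diffusion independently in the two directions. The factor $X_0=u$ then turns $du/u$ into the uniform law. ∎

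*Proof of Theorem 4.1.* Let $f\in C_c(\mathbb R)$. Expand $\mathsf m_x(f)^k$ as a sum over $k$ sites. Theorem 3.1(a) and Lemma 4.2 give
$$\mathbb E\,\mathsf m_x(f)^k\longrightarrow\mathbb E\Big(\int_{-z_-}^{z_+}f(z)X_z\,dz\Big)^k.$$
These variables are uniformly bounded, so they converge in distribution. By Theorem 3.1(b) and (S), the support of $\mathsf m_x$ lies in $[-R-1,R+1]$ with probability at least $1-2e^{-R}-o(1)$. This upgrades vague convergence to weak convergence. ∎

**Corollary 4.3.** *If $W\to\infty$, $x/\gamma\to\infty$ and $(n-x)/\gamma\to\infty$, then (1.3) holds.*

*Proof.* The function
$$w(u)=\frac{I_0(2\sqrt{\lambda(1-u)})}{I_0(2\sqrt\lambda)}$$
is smooth on $[0,1]$, and satisfies $\mathcal Aw=\lambda uw$ and $w(0)=1$. So $w(X_z)\exp(-\lambda\int_0^zX)$ is a bounded martingale. Since $\mathbb E_uX_z=ue^{-z}\to0$, we obtain $\mathbb E_u\exp(-\lambda\int_0^\infty X)=w(u)$.

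By Theorem 4.1, the limit in (1.3) equals $\int_0^1w(u)^2\,du$. The identity $2\int_0^1rI_0(ar)^2\,dr=I_0(a)^2-I_1(a)^2$ completes the proof. ∎

The law in (1.3) has mean $1$. Thus the limit law of $(1-q)^2|\mathcal C_x|$ under the Mallows measure has mean $\zeta(2)$. For $V(z)=|z|^r$ with any $1\le r<\infty$, the length and the diameter of such a cycle are both of order $W^2$ in probability.

## 5. Cycle type

Let $\ell_1\ge\ell_2\ge\cdots$ be the cycle lengths of $\pi$. We regard $\boldsymbol\ell/n=(\ell_1/n,\ell_2/n,\dots)$ as a point of
$$\nabla:=\Big\{y_1\ge y_2\ge\dots\ge0:\ \sum_iy_i\le1\Big\},$$
which is compact in the product topology. For a partition $\nu$, let $p_\nu$ denote the power sum symmetric function.

**Theorem 5.1.** *Let $W\to\infty$ and $n\to\infty$, with $n/\gamma\to\theta\in[0,\infty]$. Then $\boldsymbol\ell/n$ converges in distribution to a law $\mathrm P_\theta$ on $\nabla$ that depends only on $\theta$, and not on the model.*

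(a) *Suppose that $\theta<\infty$. Let $\nu$ be a partition of $k$ with all parts at least $2$, and split $[k]$ into groups of sizes $\nu_1,\nu_2,\dots$. Then $\int p_\nu\,d\mathrm P_\theta$ is the probability that each group lies within a block of $\mathcal K(\theta U_1,\dots,\theta U_k)$, where the $U_i$ are independent and uniform on $[0,1]$. These integrals determine $\mathrm P_\theta$.*

(b) *$\mathrm P_0$ is the Poisson–Dirichlet law with parameter $1$, and $\mathrm P_\infty$ is concentrated at $(0,0,\dots)$.*

(c) *For $0<\theta<\infty$, the coordinates sum to $1$ almost surely under $\mathrm P_\theta$, and*
$$\int p_2\,d\mathrm P_\theta=\frac{\theta-1+e^{-\theta}}{\theta^2}.$$
*In particular, the laws $\mathrm P_\theta$ are distinct.*

*Proof.* The functions $p_2,p_3,\dots$ are continuous on $\nabla$ and separate its points. By the Stone–Weierstrass theorem, it suffices to prove that $\mathbb E\,p_\nu(\boldsymbol\ell/n)$ converges for each $\nu$ as in (a).

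This expectation is the probability that, among $k$ independent uniform sites, each group lies within one cycle. The sites are distinct with probability $1-o(1)$. Theorem 3.1(a) therefore gives the convergence for $\theta<\infty$, together with (a).

For $\theta=0$, Lemma 2.2 shows that the limits agree with those for uniform permutations, whose normalized cycle type tends to the Poisson–Dirichlet law. By (1.2),
$$\mathbb E\,p_2(\boldsymbol\ell/n)\longrightarrow\tfrac12\,\mathbb E\,e^{-\theta|U_1-U_2|}.$$
This is $0$ for $\theta=\infty$, and otherwise is the strictly decreasing function of $\theta$ given in (c).

Finally, suppose that $0<\theta<\infty$. The limit in Theorem 4.1 is almost surely positive. So the expected proportion of sites on cycles shorter than $\delta n$ tends to $0$ as $\delta\to0$, after taking $W\to\infty$. Hence the limiting coordinates sum to $1$. ∎

For model (I), the case $\theta=0$ is the theorem of Gladkich and Peled. In every model, Theorem 5.1 shows that cycles of length proportional to $n$ disappear exactly when $n/W^2\to\infty$.

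## 6. Conclusion

We have shown that inversions and convex displacement statistics affect the long cycles of a permutation through the single number $\gamma$. On that scale, one coalescent describes the localized regime, the Poisson–Dirichlet regime, and the passage between them.

Our results concern convergence in distribution. We have not proved tail bounds on the scale $W^2$ that are uniform in $W$, and our hypotheses exclude the uniform measure on permutations with $|\pi(i)-i|\le W$.

It would also be interesting to treat permutations with exactly a prescribed number of inversions. Adin and Roichman [1] showed that these sets have symmetric quasisymmetric generating functions, so the formulas of Gessel and Zhuang apply to their descent statistics. We expect their cycles to obey Theorem 3.1 as well, but we have not proved this. An exact formula for the joint distribution of inversions and cycle type remains open.

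## References

[1] R. M. Adin and Y. Roichman, Matrices, characters and descents, *Linear Algebra Appl.* 469 (2015), 381–418.

[2] M. Biskup and T. Richthammer, Gibbs measures on permutations over one-dimensional discrete point sets, *Ann. Appl. Probab.* 25 (2015), 898–929.

[3] R. Drogin et al., preprint on the localization of cycles in random band permutations, 2025. (Cited from memory; none of its results is used here.)

[4] D. Elboim and R. Peled, Limit distributions for Euclidean random permutations, *Comm. Math. Phys.* 369 (2019), 457–522.

[5] S. N. Ethier and T. G. Kurtz, The infinitely-many-neutral-alleles diffusion model, *Adv. in Appl. Probab.* 13 (1981), 429–452.

[6] S. N. Ethier and T. G. Kurtz, *Markov Processes: Characterization and Convergence*, Wiley, 1986.

[7] W. Feller, *An Introduction to Probability Theory and Its Applications*, vol. II, 2nd ed., Wiley, 1971.

[8] J. Fulman, The distribution of descents in fixed conjugacy classes of the symmetric groups, *J. Combin. Theory Ser. A* 84 (1998), 171–180.

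[9] Y. V. Fyodorov and S. Muirhead, The band structure of a model of spatial random permutation, *Probab. Theory Related Fields* 179 (2021), 543–587.

[10] I. M. Gessel and C. Reutenauer, Counting permutations with given cycle structure and descent set, *J. Combin. Theory Ser. A* 64 (1993), 189–215.

[11] I. M. Gessel and Y. Zhuang, Plethystic formulas for permutation enumeration, *Adv. Math.* 375 (2020), 107370.

[12] A. Gladkich and R. Peled, On the cycle structure of Mallows permutations, *Ann. Probab.* 46 (2018), 1114–1169.

[13] J. He, T. Müller and T. Verstraaten, Cycles in Mallows random permutations, *Random Structures Algorithms* 63 (2023).

[14] R. Kenyon, D. Král', C. Radin and P. Winkler, Permutations with fixed pattern densities, *Random Structures Algorithms* 56 (2020), 220–250.

[15] J. F. C. Kingman, On the genealogy of large populations, *J. Appl. Probab.* 19A (1982), 27–43.

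[16] S. Mukherjee, Fixed points and cycle structure of random permutations, *Electron. J. Probab.* 21 (2016), no. 40.

[17] S. Mukherjee, Estimation in exponential families on permutations, *Ann. Statist.* 44 (2016), 853–875.

[18] S. Starr, Thermodynamic limit for the Mallows model on $S_n$, *J. Math. Phys.* 50 (2009), 095208.

[19] J. Trashorras, Large deviations for symmetrised empirical measures, *J. Theoret. Probab.* 21 (2008), 397–412.
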